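\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Metrics with constant Ricci eigenvalues on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Throughout, $M^n$ is a closed connected manifold of dimension $n\geq 3$. The \emph{Ricci eigenvalues} of a metric $g$ are the eigenvalues of $g^{-1}Ric_g$. By a theorem of Aubin \cite{Aubin}, $M$ has a metric for which their sum is constant. By a theorem of Gursky and Viaclovsky \cite{GV}, which builds on \cite{GaoYau}, \cite{Brooks} and \cite{Lohkamp}, it has a metric for which they are negative and their product is constant. Our first result makes every one of them constant.

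\begin{theorem}\label{const}
For each $n\geq4$ there is a constant $C_n$ with the following property. Let $r\geq3$, let $m_1,\dots,m_r$ be positive integers with sum $n$, and let $\lambda_1<\dots<\lambda_r$ be real numbers with
\[
\sum m_i\lambda_i=-1,\qquad \lambda_r-\lambda_1\geq C_n .
\]
Then $M^n$ has a $C^\infty$ metric whose Ricci eigenvalues at every point are the $\lambda_i$, with multiplicities $m_i$, if and only if $TM$ is a direct sum of subbundles of ranks $m_1,\dots,m_r$.
\end{theorem}

A closed orientable manifold of dimension $4j+3$ has two pointwise independent vector fields (see \cite{Thomas}), so we obtain

\begin{corollary}
Every closed orientable manifold of dimension $7,11,15,\dots$, and every closed parallelizable manifold of dimension at least four, has a smooth metric with constant Ricci eigenvalues. The eigenvalues may be chosen to depend only on the dimension.
\end{corollary}

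Let $\sigma_k$ be the $k$th elementary symmetric function of the eigenvalues. The next result has one part which needs no assumption on $TM$, and one part which keeps the Ricci curvature negative.

\begin{theorem}\label{sigma}
(i) For each $k\geq2$ there is an integer $n_k$, with $n_2=3$, such that every closed manifold of dimension $n\geq n_k$ has a smooth metric for which $\sigma_1(Ric),\dots,\sigma_k(Ric)$ are all constant.

(ii) Every closed parallelizable manifold of dimension $n\geq4$ has a smooth metric with $Ric<0$ for which $\sigma_2(Ric),\dots,\sigma_n(Ric)$ are all constant.
\end{theorem}

The metric in (i) solves simultaneously all the equations $\sigma_j(A^t)=\mbox{constant}$ with $j\leq k$ and $t\in\mathbf R$, where $A^t=\frac1{n-2}\big(Ric-\frac{t}{2(n-1)}Rg\big)$ is the tensor studied in \cite{GV}. For $k=2$ it has both constant scalar curvature and constant $Q$-curvature.

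These theorems follow from a general existence theorem, for which we need some terminology. Fix a smooth metric $g_0$, let $\rho$ be its scalar curvature, and let $\cS$ be the bundle of $g_0$-self-adjoint endomorphisms of $TM$. We write $\mathring Z$ for the trace-free part of $Z$.

\begin{definition}
Let $Y,Z\in\cS_x$ have eigenvalues $y_1\leq\dots\leq y_n$ and $z_1\leq\dots\leq z_n$. We say that $Z$ \emph{majorizes} $Y$ if $\tr Z=\tr Y$ and
\[
z_1+\dots+z_l\leq y_1+\dots+y_l\qquad(1\leq l<n).
\]
It does so \emph{strictly} if these $n-1$ inequalities are strict.
\end{definition}

\begin{definition}
A \emph{constraint} is a smooth subbundle $\K\subset\cS$ whose fibres $\K_x$ are compact submanifolds without boundary, invariant under orthogonal conjugation. It is \emph{separated} if each of its elements has at least three distinct eigenvalues. It is \emph{spherical} if $\K_x=\{\tr Z=\rho(x),\ |\mathring Z|=c\}$ for a constant $c>0$. A metric \emph{satisfies} $\K$ if at each $x$ its Ricci eigenvalues are those of an element of $\K_x$.
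\end{definition}

For example, smooth functions $\lambda_1<\dots<\lambda_r$ with given multiplicities define a constraint, which is separated if $r\geq3$. Our main result is the following.

\begin{theorem}\label{main}
Assume that $(n-1)\Delta_{g_0}+\rho$ is invertible, as is the case when $\rho<0$. Let $\K$ be a constraint which has a continuous section, and assume that every $Z\in\K_x$ strictly majorizes $Ric_{g_0}(x)$, for all $x\in M$.

(i) If $\K$ is separated and $n\geq4$, or if $\K$ is spherical, then $g_0$ is a $C^1$ limit of $C^\infty$ metrics satisfying $\K$.

(ii) If $\K$ is separated and $n=3$, then $g_0$ is a $C^1$ limit of $C^2$ metrics satisfying $\K$.
\end{theorem}

In Section \ref{remarks} we show that the hypotheses on $g_0$ are close to necessary. The eigenvalues in Theorem \ref{const} have both signs, and the method does not treat metrics with only one or two constant eigenvalues. In particular it does not produce Einstein metrics.

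To express the problem as a differential equation, write $g=g_0(b\,\cdot,b\,\cdot)$ with $b\in\cS$ positive, and put
\[
\cR(g)=b\,(g^{-1}Ric_g)\,b^{-1}\in\cS .
\]
Then $g$ satisfies $\K$ exactly when $\cR(g)$ is a section of $\K$. Norms and covariant derivatives will refer to $g_0$. The operator has the form
\begin{align}\label{quasi}
\cR(g)=a(x,g)\nabla^2g+c(x,g,\nabla g),
\end{align}
where $c$ is a polynomial of degree two in $\nabla g$. We study its symbol in Section \ref{symbol} and its trace in Section \ref{scalar}. We construct $C^2$ solutions in Section \ref{C2}. Section \ref{Cinf} contains the estimate which gives smooth ones, and the theorems are proved in Sections \ref{proof} and \ref{appl}.

The conformal method of \cite{GV} has one unknown function, and so prescribes one function of the eigenvalues; see \cite{DN} and \cite{FG} for recent work on it. The scalar curvature was prescribed by Kazdan and Warner \cite{KW}, and Lohkamp proved $h$-principles for upper bounds on the Ricci curvature \cite{Lohkamp2}. Local existence for prescribed Ricci curvature was studied in \cite{DeTurck} and \cite{DY}, and for constant Ricci eigenvalues in dimension three in \cite{KP} and \cite{ST}. The compact examples with constant Ricci eigenvalues that we know of come from special structures, such as homogeneous spaces, Einstein metrics and isoparametric hypersurfaces (see \cite{BKV}).

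Section \ref{C2} is a convex integration argument in the manner of Nash \cite{Nash}, Gromov \cite{Gromov}, and De Lellis and Sz\'ekelyhidi \cite{DS}. Section \ref{Cinf} uses K\"all\'en's idea of absorbing errors by readjusting amplitudes \cite{Kallen}, together with the multiphase expansions of nonlinear geometric optics (see \cite{JMR}). Convex integration usually gives solutions of low regularity, because each frequency must be large compared with the reciprocal of the amplitude. Here the symbol is surjective in generic directions and still has a kernel. This lets us use frequencies which are arbitrarily small powers of that reciprocal, and the iteration then converges in $C^\infty$.

\section{The symbol}\label{symbol}
Until the end of Section \ref{proof}, $g_0$ and $\K$ are as in Theorem \ref{main}. In particular $\tr Z=\rho(x)$ on $\K_x$. We write $u^2=u\otimes u$ and $u\odot v=u\otimes v+v\otimes u$.

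Given $g$ and $H\in\cS$, let $H^\flat=g_0(Hb\,\cdot,b\,\cdot)$. The linearization of $\cR$ at $g$ sends $\mu^{-2}H^\flat e^{i\mu\phi}$ to $(B_\xi H)e^{i\mu\phi}+O(\mu^{-1})$, where
\begin{align}\label{B}
\xi=b^{-1}\nabla\phi,\qquad B_\xi H=\tfrac12\big(|\xi|^2H+(\tr H)\,\xi^2-\xi\odot H\xi\big).
\end{align}
Let $\xi\neq0$. Every $S=B_\xi H$ satisfies $2S\xi=(\tr S)\xi$, and $B_\xi$ is injective on $\{H\xi=0\}$. Counting dimensions gives
\begin{align}\label{image}
\operatorname{im}B_\xi=\{S:2S\xi=(\tr S)\xi\}=\{\xi\odot y-\langle\xi,y\rangle I: y\in T_xM\}^\perp .
\end{align}
If $\tr S=0$ and $S\xi=0$, then $S=B_\xi(2|\xi|^{-2}S)$.

For $Z\in\K_x$, let $\cT_Z$ and $\cN_Z$ be the tangent and normal spaces of $\K_x$ in $\cS_x$, and let $\Pi_Z$ be the projection onto $\cN_Z$. We have $I\in\cN_Z$, and we denote by $\mathring\cN_Z$ the trace-free part of $\cN_Z$. Near $Z$ the fibre is a graph
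\begin{align}\label{graph}
\{Z+S+\Psi_Z(S):S\in\cT_Z\},\qquad \Psi_Z(S)=Q_Z(S)+O(|S|^3)\in\mathring\cN_Z,
\end{align}
where $Q_Z$ is quadratic. We use the same letter for the associated bilinear map.

Let $u,v$ be orthonormal eigenvectors of $Z$ with eigenvalues $z_u\neq z_v$. Rotating $Z$ through an angle $\vartheta$ in their plane gives the curve
\begin{align}\label{rot}
Z\pm\vartheta(z_v-z_u)\,u\odot v+\vartheta^2(z_v-z_u)(u^2-v^2)+O(\vartheta^3)
\end{align}
in $\K_x$. Hence
\begin{align}\label{Q}
u\odot v\in\cT_Z,\qquad Q_Z(u\odot v)=\frac{\Pi_Z(u^2-v^2)}{z_v-z_u}.
\end{align}
In particular, the elements of $\cN_Z$ preserve the eigenspaces of $Z$.

\begin{definition}
A vector $\xi$ is \emph{noncharacteristic} at $Z$ if $\Pi_ZB_\xi:\cS_x\to\cN_Z$ is surjective. Equivalently, the polynomial $P_Z(\xi)=\det\big(\Pi_ZB_\xi B_\xi^*|_{\cN_Z}\big)$ is positive at $\xi$. In this case we put
\[
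V(Z,\xi)=\cT_Z\cap\operatorname{im}B_\xi=\{S\in\cT_Z:S\xi=0\}.
\]
\end{definition}
The intersection is transverse, so $V$ is a smooth vector bundle over the open set of noncharacteristic pairs $(Z,\xi)$. For the rest of this section we are in case (i) of Theorem \ref{main}.

\begin{proposition}\label{span}
For every $Z\in\K$ we have $P_Z\not\equiv0$. The tensors $Q_Z(S)$, with $\xi$ noncharacteristic and $S\in V(Z,\xi)$, span $\mathring\cN_Z$.
\end{proposition}
\begin{proof}
By (\ref{image}), a vector $\xi\neq0$ is noncharacteristic if $\xi\odot y\in\cN_Z$ implies $y=0$.

Let $\K$ be separated, and let subscripts denote components in the eigenspaces of $Z$. Suppose that all $\xi_i$ are nonzero and that $\xi\odot y\in\cN_Z$. Then $\xi_i\otimes y_j+y_i\otimes\xi_j=0$ for $i\neq j$. Thus $y_i=c_i\xi_i$, with $c_i+c_j=0$ for $i\neq j$. There are at least three eigenspaces, so $y=0$, and $\xi$ is noncharacteristic.

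Since $n\geq4$, we can write $T_xM=E'\oplus E''$, where $E'$ and $E''$ are sums of eigenspaces and both have dimension at least two. Let $u\in E'$ and $v\in E''$ be unit eigenvectors. Choose $\xi\perp u,v$ with nonzero components in both $E'$ and $E''$, and approximate it by vectors $\tilde\xi$ with all $\tilde\xi_i\neq0$. Let $\tilde u,\tilde v$ be the projections of $u,v$ to $E'\cap\tilde\xi^\perp$ and $E''\cap\tilde\xi^\perp$. Then $\tilde u\odot\tilde v$ lies in $V(Z,\tilde\xi)$ and tends to $u\odot v$. By (\ref{Q}), the span in question contains $\Pi_Z(u^2-v^2)$. These tensors $u^2-v^2$ span all trace-free elements of $\cS_x$ which preserve the eigenspaces, and the claim follows.

Let $\K$ be spherical, so that $\cN_Z$ is spanned by $I$ and $Z$. Choose unit eigenvectors $u,v$ with $z_u\neq z_v$, and $0\neq\xi\perp u,v$. If $\xi\odot y=cI+c'Z$, evaluation on $(u,u)$ and $(v,v)$ gives $c=c'=0$. So $\xi$ is noncharacteristic. Moreover $u\odot v\in V(Z,\xi)$, and $Q_Z(u\odot v)=-\mathring Z/|\mathring Z|^2$.
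\end{proof}

Let $G_Z\subset\mathring\cN_Z$ be the interior of the convex cone generated by the tensors in Proposition \ref{span}. It is nonempty. It consists of the finite sums $\frac12\sum Q_Z(S_l)$, $S_l\in V(Z,\xi_l)$, whose terms span $\mathring\cN_Z$. Such a representation persists under small perturbations, so $\bigcup G_Z$ is open in the bundle $\mathring\cN\to\K$. A partition of unity, followed by averaging over the orthogonal group, gives a smooth equivariant section $\omega(Z)\in G_Z$. In the spherical case we take $\omega=-\mathring Z$. For small $\delta\geq0$,
\[
\K^\delta=\{Z+\delta\omega(Z):Z\in\K\}
\]
is again a constraint satisfying the hypotheses of Theorem \ref{main}(i). For $Z\in\K^\delta$, the symbols $\cN_Z,Q_Z,\dots$ will refer to $\K^\delta$.

\begin{lemma}\label{decomp}
There is $\eta>0$ such that each $Z^*\in\K$ has a finite list of vectors $\xi_l^*$ with the following property. Let $0\leq s\leq\eta$. Let $Z\in\K^s$, vectors $\xi_l$, and $D\in\mathring\cN_Z$ lie over one point of $M$, within distance $3\eta$ of $Z^*$, $\xi_l^*$ and $\omega(Z^*)$ respectively. Then there are $S_l\in V(Z,\xi_l)$, depending smoothly on these data, such that
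\[
D=\tfrac12\sum_lQ_Z(S_l),
\]
and the map $(c_l)\mapsto\sum c_lQ_Z(S_l)\in\mathring\cN_Z$ has a right inverse depending smoothly on the data. The length of the list, the numbers $|\xi_l|^{\pm1}$, and the derivatives of each order of all these functions are bounded independently of $Z^*$.
\end{lemma}
Here distances are measured in the Sasaki metrics of the bundles.
\begin{proof}
Fix $Z^*$ and a representation $\omega(Z^*)=\frac12\sum Q_{Z^*}(S_l^*)$ as above. For nearby data, transport $S_l^*$ by a local trivialization and project it to $S_l'\in V(Z,\xi_l)$. The $Q_Z(S_l')$ still span. Applying the least squares right inverse to $D-\frac12\sum Q_Z(S_l')$ gives $D=\frac12\sum c_lQ_Z(S'_l)$ with $c_l$ near $1$. Put $S_l=\sqrt{c_l}\,S_l'$. The same formulas serve for all points of $\K$ near $Z^*$, so uniformity follows from compactness.
\end{proof}

\section{The scalar curvature}\label{scalar}
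Since $Q_Z$ is trace-free, the trace of the equation must be solved separately. Let $\cU_\eps$ be the set of smooth metrics with $\|g-g_0\|_{C^{1,1/2}}<\eps$, and put $\cP_g=(n-1)\Delta_g+R_g$. The linearization of the scalar curvature sends $wg$ to $-\cP_gw$.

\begin{lemma}\label{conf}
There are $\eps_0,C>0$ such that the following holds for $g\in\cU_{2\eps_0}$.

(i) If $\|R_g-\rho\|_{C^0}\leq\eps_0$, then $\cP_g$ is invertible and $\|w\|_{C^0}\leq C\|\cP_gw\|_{C^0}$.

(ii) If $\|R_g-\rho\|_{C^{1/2}}\leq\eps_0$, there is a smooth $v$ with $R_{e^{2v}g}=\rho$ and
\[
\|v\|_{C^{2,1/2}}\leq C\|R_g-\rho\|_{C^{1/2}},\qquad
|\cR(e^{2v}g)-\cR(g)|\leq C(1+|\cR(g)|)\|v\|_{C^2}.
\]
\end{lemma}
\begin{proof}
In (i), $\cP_g$ is close to $\cP_{g_0}$ as an operator $W^{2,2n}\to L^{2n}$. In (ii) the equation is
\begin{align}\label{yam}
2(n-1)\Delta_gv+(n-1)(n-2)|dv|_g^2+\rho(e^{2v}-1)=R_g-\rho .
\end{align}
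Its linear part is close to $2\cP_{g_0}$ as an operator $C^{2,1/2}\to C^{1/2}$, and its nonlinear part is uniformly quadratic. The contraction principle gives $v$, and elliptic regularity gives its smoothness (see \cite{GT}). The last estimate follows from the conformal transformation law of $Ric$.
\end{proof}

\begin{lemma}\label{wave}
Let $g\in\cU_{\eps_0}$ have $R_g=\rho$. Let $\phi$ be a smooth function on an open set $U$, with $\xi=b^{-1}\nabla\phi\neq0$. Let $W(x,\theta)\in\cS_x$ be smooth and compactly supported in $U\times S^1$, with mean zero in $\theta$, and with $\tr W=0$ and $W\xi=0$. Then there are smooth metrics $g_\mu$ of scalar curvature $\rho$ such that, as $\mu\to\infty$, we have $g_\mu\to g$ in $C^{1,1/2}$ and, uniformly,
\[
\cR(g_\mu)=\cR(g)+W(x,\mu\phi)+o(1),\qquad
|\nabla^2(g_\mu-g)|\leq C\max_\theta|W(x,\theta)|+o(1).
\]
The constant $C$ depends only on $g_0$.
\end{lemma}
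\begin{proof}
Let $H$ be the solution of $-\partial_\theta^2H=2|\xi|^{-2}W$ with mean zero. By (\ref{quasi}) and (\ref{B}),
\[
\cR\big(g+\mu^{-2}H^\flat(x,\mu\phi)\big)=\cR(g)+W(x,\mu\phi)+\mu^{-1}E(x,\mu\phi,\mu^{-1})
\]
with $E$ smooth. The scalar curvature is therefore $\rho+O(\mu^{-1/2})$ in $C^{1/2}$. Now apply Lemma \ref{conf}(ii).
\end{proof}

\section{$C^2$ solutions}\label{C2}
In this section $n\geq3$, and $\K$ is separated or spherical.

\begin{proposition}\label{C2prop}
For every $\eps\in(0,\eps_0]$ there is a sequence of metrics $g_i\in\cU_\eps$, convergent in $C^2$, with $R_{g_i}=\rho$ and $\dist(\cR(g_i),\K_x)\to0$ uniformly in $x$.
\end{proposition}

We start with a consequence of majorization.

\begin{lemma}\label{major}
If $Z\in\K_x$ majorizes $Y$, there are an orthonormal eigenbasis $e_i$ of $Z$, with eigenvalues $z_i$, and numbers $c_{ij}\in[0,1]$ such that
\[
Y-Z-\sum_{z_i<z_j}c_{ij}(z_j-z_i)(e_i^2-e_j^2)\in\cT_Z .
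\]
\end{lemma}
\begin{proof}
Choose the basis so that the quadratic form $Y$ is diagonal on each eigenspace of $Z$. By (\ref{Q}) we may replace $Y$ by its diagonal $y=(y_i)$. By the theorems of Schur and Rado (see \cite{MO}), $y$ is a convex combination of permutations of $z=(z_i)$. So we may assume that it is a permutation.

For each $\tau\in\mathbf R$, the sets $\{i:z_i\leq\tau<y_i\}$ and $\{j:y_j\leq\tau<z_j\}$ have equally many elements. Match them in increasing order, and let $m_{ij}$ be the measure of the set of $\tau$ for which $i$ is matched with $j$. This set lies in $[z_i,z_j)$. Since $y_i-z_i=\int(1_{y_i>\tau}-1_{z_i>\tau})\,d\tau$, we have $Y-Z=\sum m_{ij}(e_i^2-e_j^2)$.
\end{proof}

\begin{lemma}\label{step}
For each $s_0\in(0,1)$ there is a constant $C$ with the following property. Let $s\in[s_0,1]$ and $0<\delta<1/C$. Let $g\in\cU_{\eps_0}$ have $R_g=\rho$. Let $Z$ and $Y$ be smooth sections of $\K$ and $\cS$, with $Z$ majorizing $Y$. Then there are a smooth section $Z'$ of $\K$ and a smooth metric $g'$, arbitrarily close to $g$ in $C^{1,1/2}$, such that $R_{g'}=\rho$, $\|g'-g\|_{C^2}\leq C\delta^{1/2}$, and
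\[
|\cR(g')-\cR(g)-s(Z'-Z)+\delta(Y-Z)|\leq C\delta^{3/2}.
\]
\end{lemma}
\begin{proof}
All implied constants will be independent of $g,Z,Y$ and $\delta$. Call a tensor $E$ \emph{negligible} if $E=O(\delta)$ and $\Pi_ZE=O(\delta^{3/2})$.

Cover $M$ by balls with bounded overlap, so small that $Z$, $Y$, $b$ and $g_0$ vary by at most $\delta$ in normal coordinates on each. Take subordinate smooth functions $\chi$ with $\sum\chi^2=1$, and apply Lemma \ref{major} at the centre of each ball. For each ball and each pair with $z_i<z_j$ we perform one operation, which changes both the metric and the section. The operations are performed successively. Each moves the section by $O(\delta^{1/2})$ inside its ball only, and moves the metric arbitrarily little in $C^{1,1/2}$. Thus the current section $\tilde Z$ always equals $Z+O(\delta^{1/2})$.

To define the operation, choose $l\neq i,j$, with $z_l\neq z_i,z_j$ in the separated case. In both cases $e_l\odot e_i$ and $e_l\odot e_j$ lie in $\cT_Z$ at the centre. Let $\phi$ be linear in normal coordinates, with $b^{-1}\nabla\phi=e_l$ at the centre. Here $b$ refers to the current metric. Let $\xi$ be the unit field in the direction of $b^{-1}\nabla\phi$, and choose orthonormal fields $u,v\perp\xi$ within $O(\delta)$ of $e_i,e_j$. Let $\tilde Z(\theta)$ be the rotation of $\tilde Z$ in the plane of $u,v$ through the angle
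\[
\chi\,(2c_{ij}\delta/s)^{1/2}\cos\theta .
\]
By (\ref{rot}), its mean over $\theta$ is
\begin{align}\label{mean}
\tilde Z+s^{-1}\delta\chi^2c_{ij}(z_j-z_i)(e_i^2-e_j^2)+O(\delta^{3/2}).
\end{align}
Let $W$ be $\tilde Z(\theta)$ minus this mean. Then $W$ is trace-free and $O(\delta^{1/2})$. The rotation fixes $\xi$, and the component of $\tilde Z\xi$ in the plane of $u,v$ is $O(\delta^{1/2})$. Hence $W\xi$ lies in that plane and is $O(\delta)$. It follows that $\xi\odot W\xi$ is negligible, and that $W-\xi\odot W\xi$ is trace-free and annihilates $\xi$. We apply Lemma \ref{wave} to $s(W-\xi\odot W\xi)$, and replace $\tilde Z$ by $\tilde Z(\mu\phi)$. At each operation we take $\mu$ so large that the $o(1)$ terms have total size at most $\delta^2$.

Let $g'$ and $Z''$ be the final metric and section. The $C^2$ bound follows from the bounded overlap. By (\ref{mean}) and Lemma \ref{major},
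\[
E=\cR(g')-\cR(g)-s(Z''-Z)+\delta(Y-Z)
\]
is negligible. Since $Z''=Z+O(\delta^{1/2})$, the point $Z''+E/s$ lies within $O(\delta^{3/2})$ of $\K_x$. We let $Z'$ be its nearest point projection.
\end{proof}

\begin{proof}[Proof of Proposition \ref{C2prop}]
Let $Z_0$ be a smooth section of $\K$, and define $Y_0$ by
\[
\cR(g_0)=(1-s_0)Y_0+s_0Z_0 .
\]
By strict majorization and compactness, we can fix $s_0,c>0$ so that every $Z\in\K_x$ majorizes $Y_0(x)+E$ whenever $\tr E=0$ and $|E|\leq c$. For small $\gamma>0$ put $\delta_i=(1-s_0)\gamma(1-\gamma)^i$ and $s_{i+1}=s_i+\delta_i$, so that $s_i\to1$. We construct $g_i$ and sections $Z_i$ of $\K$ such that
\[
E_i=\cR(g_i)-(1-s_i)Y_0-s_iZ_i
\]
is trace-free and $|E_i|\leq c\delta_i$. We have $E_0=0$. Given $(g_i,Z_i)$, apply Lemma \ref{step} with $s=s_{i+1}$, $\delta=\delta_i$ and $Y=Y_0+E_i/\delta_i$, staying in $\cU_\eps$. Its conclusion reads $|E_{i+1}|\leq C\delta_i^{3/2}$, which is at most $c\delta_{i+1}$ if $\gamma$ is small. The sequence converges in $C^2$ because $\sum\delta_i^{1/2}<\infty$.
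\end{proof}

\section{Higher order estimate}\label{Cinf}
We return to case (i) of Theorem \ref{main}. The constant $\eta$ is that of Lemma \ref{decomp}.

\begin{proposition}\label{stage}
For each integer $N\geq2$ there is $\bar\delta(N)>0$ with the following property. Let $0<\delta\leq\bar\delta(N)$ and $L\geq\delta^{-1/N}$. Let $g\in\cU_{\eps_0}$ satisfy $R_g=\rho$ and
\begin{align}\label{hyp}
\dist(\cR(g),\K_x^\delta)\leq\eta\delta,\qquad \|g\|_{C^j}\leq L^j\quad(1\leq j\leq3N+20).
\end{align}
Put $\delta'=\delta^{52}$. Then there is a smooth metric $g'$ with $R_{g'}=\rho$ and
\begin{gather}
\label{out1}
\dist(\cR(g'),\K_x^{\delta'})\leq\eta\delta',\qquad \|g'\|_{C^j}\leq L^{26j}\quad(1\leq j\leq3N+23),\\
\label{out2}
\|g'-g\|_{C^{1,1/2}}\leq\delta^{1/3},\qquad\|g'-g\|_{C^j}\leq\delta^{1/3}L^{25j}\quad(j\leq N).
\end{gather}
\end{proposition}

The proof occupies this section. Constants may depend on $N$, $g_0$, $\K$ and the number of derivatives taken, but not on $g$, $\delta$ or $L$. Note that $L$ is large when $\delta$ is small. We put
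\[
\nu=L^5,\qquad\mu=\nu^5,\qquad\kappa=\delta^{1/2}+\nu^{-1}\leq2\delta^{1/N}.
\]
For a smooth tensor $f$, we write $f=\bO(\eps)$ if $\|f\|_{C^j}\leq C_j\eps\nu^j$ for all $j\geq0$.

\medskip\noindent\textbf{Smoothing.}
Apply to $g$ a Nash--Moser smoothing operator (see \cite{Hamilton}) at frequency $L^2$. The resulting metric $\bar g$ satisfies
\begin{align}\label{smooth}
\|\bar g\|_{C^{j+1}}\leq C_jL^{2j}\quad(j\geq0),\qquad
\|\bar g-g\|_{C^j}\leq CL^{2j-3N-20}\quad(j\leq N).
\end{align}
By (\ref{quasi}), $|\cR(\bar g)-\cR(g)|\leq CL^{-3N-16}\leq C\delta^2\nu^{-3}$. Let $Z$ be the nearest point projection of $\cR(\bar g)$ to $\K_x^{\delta'}$, and let $D=\cR(\bar g)-Z\in\cN_Z$. We drop the subscript $Z$ from $\Pi$, $\Psi$ and $Q$. From now on $b$ and $\flat$ refer to $\bar g$.

The $C^j$ norms of $\cR(\bar g)$, $Z$ and $D$ are at most $C_jL^{4j}$. Also $|D|\leq C\delta$ and $|\tr D|\leq C\delta^2\nu^{-3}$. We interpolate between $C^0$ and $C^m$ with $m\geq\max(j,2N+15)$, and use $\delta\geq L^{-N}$, to get
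\begin{align}\label{D}
Z=\bO(1),\qquad D=\bO(\delta),\qquad\tr D=\bO(\delta^2\nu^{-3}).
\end{align}
By (\ref{hyp}), at each point there is $Z^*\in\K_x$ with
\begin{align}\label{near}
|Z-Z^*|\leq C\delta,\qquad|\delta^{-1}\mathring D-\omega(Z^*)|\leq\eta+C\delta .
\end{align}

\medskip\noindent\textbf{Choice of phases.}
Cover $M$ by balls $U_q$ of radius $\nu^{-1}$, each meeting a bounded number of the others. Choose subordinate functions $\chi_q=\bO(1)$ with $\sum\chi_q^2=1$. On each ball $Z$ and $b$ vary by $O(L^{-1})$. At the centre $x_q$, (\ref{near}) and Lemma \ref{decomp} give vectors $\xi_l^*$. For each index $\alpha=(q,l)$ we choose a function $\phi_\alpha$, linear in normal coordinates about $x_q$, such that $\xi_\alpha=b^{-1}\nabla\phi_\alpha$ is within $\eta$ of $\xi^*_l$ at $x_q$. We write $\chi_\alpha=\chi_q$ and $U_\alpha=U_q$.

For an integer vector $\bk=(k_\alpha)$ put
\[
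|\bk|=\sum|k_\alpha|,\qquad\phi_\bk=\sum k_\alpha\phi_\alpha,\qquad\xi_\bk=\sum k_\alpha\xi_\alpha,\qquad U_\bk=\bigcap_{k_\alpha\neq0}U_\alpha .
\]
For $\bk=0$ the intersection is understood to be $M$. Let $d=110^{108N}$.

\begin{lemma}\label{nonres}
The $\phi_\alpha$ can be chosen so that $P_Z(\xi_\bk)\geq1/C$ on $U_\bk$ whenever $0<|\bk|\leq d$.
\end{lemma}
\begin{proof}
Order the indices and choose the vectors $\xi_\alpha(x_q)$ one at a time. When we reach $\alpha$, consider those $\bk$ with $|\bk|\leq d$ and $U_\bk\neq\emptyset$ whose last nonzero entry is $k_\alpha$. Their number is bounded. For each of them $\xi_\bk(x_q)=k_\alpha\xi+\zeta_\bk$, where $\xi$ is the vector to be chosen, and $\zeta_\bk$ is bounded and already known.

By Proposition \ref{span}, the product $\prod_\bk P_{Z(x_q)}(k_\alpha\xi+\zeta_\bk)$ belongs to a fixed compact family of nonzero, nonnegative polynomials in $\xi$. Its maximum on $|\xi-\xi_l^*|\leq\eta$ is therefore bounded below, and we choose $\xi$ at a maximum. Every factor is bounded above, so every factor is bounded below. Finally, each factor varies by $O(L^{-1})$ on $U_q$.
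\end{proof}

A \emph{profile} is a formal real sum
\[
f=\sum_{\bk}f_\bk(x)e^{i\mu\phi_\bk(x)}
\]
with smooth coefficients $f_\bk$ compactly supported in $U_\bk$. Its degree is the largest $|\bk|$ which occurs. Degrees will be bounded in terms of $N$, so a bounded number of terms is present at each point. We call $f_0$ the \emph{mean} of $f$, and say that $f$ is \emph{slow} if $f=f_0$. Products and derivatives of profiles are profiles.

We write $f=\bO(\eps)$ if every $f_\bk=\bO(\eps)$. Then $\nabla f=\bO(\mu\eps)$, and $\nabla f=\bO(\nu\eps)$ if $f$ is slow. We write
\[
f=\bO'(\eps)\quad\mbox{if}\quad f=\bO(\eps)\ \mbox{ and }\ f_0=\bO(\delta^{1/2}\eps).
\]
For $f$ with values in $\cS$, put $Bf=\sum(B_{\xi_\bk}f_\bk)e^{i\mu\phi_\bk}$.

\medskip\noindent\textbf{Linearization.}
Let $\hat\cR(h)$ be the Taylor polynomial of degree $110$ of $\cR(\bar g+h)$ in the variables $(h,\nabla h,\nabla^2h)$. Let $\hat\Psi$ be the Taylor polynomial of $\Psi$ of the same degree. In view of (\ref{graph}), we wish to make
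\[
F(h)=\Pi X-\hat\Psi(X^\top),\qquad X=\hat\cR(h)-Z,\quad X^\top=X-\Pi X,
\]
very small. If $h$ is a profile, so is $F(h)$, and its degree is at most $110^2$ times that of $h$. Also $\tr F(h)=\tr\hat\cR(h)-\rho$. We use only perturbations
\begin{align}\label{h}
h=w\bar g+\mu^{-2}f^\flat,\qquad w=\bO(\delta\nu^{-3})\mbox{ slow},\qquad f=\bO(\delta^{1/2}),\quad f_0=0 .
\end{align}

\begin{lemma}\label{lin}
Let $h$ be as in (\ref{h}).

(i) If $f'=\bO(\eps)$ has mean zero and $\eps\leq\delta^{1/2}$, then adding $f'$ to $f$ changes $\hat\cR(h)$ by $Bf'+\bO'(\kappa\nu^{-3}\eps)$.

(ii) If $w'=\bO(\eps)$ is slow and $\eps\leq\delta\nu^{-3}$, then adding $w'$ to $w$ changes $\hat\cR(h)$ by $\bO(\nu^2\eps)$, and changes its trace by $-\cP_{\bar g}w'+\bO(\delta^{1/2}\eps)$.
\end{lemma}
\begin{proof}
By (\ref{quasi}) and (\ref{smooth}), each monomial of $\hat\cR$ contains at most two derivatives of $h$ in total. Its coefficient is slow. The coefficient is $\bO(\nu)$ if the monomial contains no derivative, and $\bO(1)$ otherwise. Before and after either change we have
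\begin{align}\label{hsize}
h=\bO(\delta^{1/2}\kappa\nu^{-3}),\qquad\nabla h=\bO(\delta^{1/2}\nu^{-2}),\qquad\nabla^2h=\bO(\delta^{1/2}).
\end{align}
Let $h'$ be the increment of $h$.

In (i), $\nabla^jh'=\bO(\mu^{j-2}\eps)$. The linear part of $\hat\cR$ changes by $Bf'$ plus a profile of mean zero which is $\bO(\nu\mu^{-1}\eps)$, and $\nu\mu^{-1}=\nu^{-4}\leq\kappa\nu^{-3}$. In the nonlinear part, a term containing $\nabla^2h'$ has an undifferentiated factor, and so is $\bO(\delta^{1/2}\kappa\nu^{-3}\eps)$. The other terms are $\bO(\delta^{1/2}\mu^{-1}\eps)$, which is smaller.

In (ii), $\nabla^jh'=\bO(\nu^j\eps)$. The linear part changes by $\bO(\nu^2\eps)$, with trace $-\cP_{\bar g}w'$. By (\ref{hsize}) the nonlinear part changes by $\bO(\delta^{1/2}\eps)$.
\end{proof}

\medskip\noindent\textbf{Approximate solutions.}
By (\ref{D}), (\ref{near}) and Lemma \ref{decomp}, there are sections $S_\alpha=\bO(1)$ of $V(Z,\xi_\alpha)$ with $\mathring D=\frac\delta2\sum_lQ(S_{(q,l)})$ on $U_q$. For slow functions $c=(c_\alpha)$ put
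\[
f[c]=\sum_\alpha2|\xi_\alpha|^{-2}c_\alpha\chi_\alpha S_\alpha\cos\mu\phi_\alpha,
\]
so that $Bf[c]=\sum c_\alpha\chi_\alpha S_\alpha\cos\mu\phi_\alpha$ takes values in $\cT_Z$. Let $f^1$ be $f[c]$ with all $c_\alpha=\delta^{1/2}$, and let $W=Bf^1$. Taking means, we find
\begin{align}\label{means}
Q(W)_0=\mathring D,\qquad 2Q(W,Bf[c])_0=\delta^{1/2}\sum_\alpha\chi_\alpha^2c_\alpha Q(S_\alpha).
\end{align}

\begin{lemma}\label{iter}
For $1\leq p\leq54N$ there is $h$ as in (\ref{h}), of degree at most $110^{2(p-1)}$, such that $X^\top=W+\bO(\delta^{1/2}\kappa)$ and
\[
F(h)=\bO'(\delta^{1/2}\kappa^p),\qquad\tr F(h)=\bO'(\delta^{1/2}\kappa^p\nu^{-3}).
\]
\end{lemma}
\begin{proof}
For $p=1$ take $w=0$ and $f=f^1$. Lemma \ref{lin}(i) gives $X=D+W+\bO'(\delta^{1/2}\kappa\nu^{-3})$. Hence $F=D-Q(W)+\bO'(\delta^{1/2}\kappa)$. Since $Q(W)=\bO(\delta)$, the claims follow from (\ref{D}) and (\ref{means}).

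Suppose that $h$ is given for some $p<54N$. Write $F=F(h)$ and $\eps=\delta^{1/2}\kappa^p$. We make three corrections.

First, $F$ has degree at most $d$. By Lemma \ref{nonres} we can solve
\[
\Pi Bf'=-(F-F_0)
\]
term by term, with $f'=\bO(\eps)$ of mean zero. The supports of the coefficients are preserved.

Second, the slow tensor $\mathring F_0-2Q(W,(Bf')^\top)_0$ takes values in $\mathring\cN_Z$ and is $\bO(\delta^{1/2}\eps)$. Apply to it, on each $U_q$, the right inverse of Lemma \ref{decomp}. By (\ref{means}) we obtain $c_\alpha=\bO(\eps)$ such that $f''=f'+f[c]$ satisfies
\begin{align}\label{corr}
\Pi Bf''=-(F-F_0),\qquad2Q(W,(Bf'')^\top)_0=\mathring F_0 .
\end{align}

Third, solve $\cP_{\bar g}w'=\tr F_0$. Lemma \ref{conf}(i), followed by the interior Schauder estimates on balls of radius $\nu^{-1}$, gives $w'=\bO(\delta^{1/2}\eps\nu^{-3})$.

Now add $f''$ to $f$ and $w'$ to $w$. By Lemma \ref{lin}, $X$ changes by $Bf''+\bO'(\kappa\eps)$, which preserves the estimate for $X^\top$. Since $\eps\leq\delta^{1/2}\kappa$, the term $\hat\Psi(X^\top)$ changes by
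\[
2Q(W,(Bf'')^\top)+\bO(\delta^{1/2}\kappa\eps).
\]
The first term is $\bO(\delta^{1/2}\eps)$ and has mean $\mathring F_0$, so it equals $\mathring F_0+\bO'(\kappa\eps)$. By (\ref{corr}), the new value of $F$ is
\[
F_0-\mathring F_0+\bO'(\kappa\eps)=\bO'(\kappa\eps).
\]
By Lemma \ref{lin} again, its trace is
\[
\tr F-\tr(F-F_0)-\cP_{\bar g}w'+\bO'(\kappa\nu^{-3}\eps)+\bO(\delta\nu^{-3}\eps)=\bO'(\kappa\nu^{-3}\eps).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{stage}]
Take $p=54N$ in Lemma \ref{iter}, so that $\kappa^p\leq C\delta^{54}$. Regard $h$ as a tensor on $M$, and put $\tilde g=\bar g+h$. By Taylor's formula, each term of $\cR(\tilde g)-\hat\cR(h)$ contains at least $109$ undifferentiated factors $h$. By (\ref{hsize}), its $C^j$ norm is at most $C_j\delta^{54}\nu^{-3}\mu^j$. Also $|\Psi(X^\top)-\hat\Psi(X^\top)|\leq C\delta^{55}$. Therefore
\[
\dist(\cR(\tilde g),\K_x^{\delta'})\leq C\delta^{54},\qquad
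\|R_{\tilde g}-\rho\|_{C^j}\leq C_j\delta^{54}\nu^{-3}\mu^j .
\]
Since $\mu^{1/2}\leq\nu^3$, we get $\|R_{\tilde g}-\rho\|_{C^{1/2}}\leq C\delta^{54}$. By (\ref{smooth}) and (\ref{hsize}), $\|\tilde g-g\|_{C^2}\leq C\delta^{1/2}$, so Lemma \ref{conf}(ii) applies. It gives $g'=e^{2v}\tilde g$ with
\[
R_{g'}=\rho,\qquad\|v\|_{C^{2,1/2}}\leq C\delta^{54},\qquad\dist(\cR(g'),\K_x^{\delta'})\leq C\delta^{54}.
\]
After rescaling balls of radius $\mu^{-1}$ to unit size, the coefficients of (\ref{yam}) are bounded in every $C^j$. The Schauder estimates then give $\|v\|_{C^j}\leq C_j\delta^{54}\mu^j$. We conclude that $\|g'\|_{C^j}\leq C_j\mu^j$ for all $j$, that $\|g'-g\|_{C^{1,1/2}}\leq C\delta^{1/2}$, and that $\|g'-g\|_{C^j}\leq C\delta^{1/2}\mu^j$ for $j\leq N$. As $\mu=L^{25}$, these imply (\ref{out1}) and (\ref{out2}) when $\delta$ is small.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
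Part (ii) follows from Proposition \ref{C2prop}. For part (i), let $\eps\in(0,\eps_0]$. Put $\delta_{i+1}=\delta_i^{52}$, where $\delta_1\leq\bar\delta(2)$ is so small that $\sum\delta_i^{1/3}<\eps/2$. Put $N_1=2$. Let $N_{i+1}=N_i+1$ if $\delta_{i+1}\leq\bar\delta(N_i+1)$, and $N_{i+1}=N_i$ otherwise. Then $\delta_i\leq\bar\delta(N_i)$ for all $i$, and $N_i\to\infty$.

Proposition \ref{C2prop}, applied to $\K^{\delta_1}$, gives a smooth metric $g_1\in\cU_{\eps/2}$ with $R_{g_1}=\rho$ and $\dist(\cR(g_1),\K_x^{\delta_1})\leq\eta\delta_1$. Choose $L_1\geq\delta_1^{-1/2}$ so large that (\ref{hyp}) holds, and put
\[
L_{i+1}=\max\big(L_i^{26},\ \delta_{i+1}^{-1/N_{i+1}}\big).
\]
Proposition \ref{stage} now produces metrics $g_i\in\cU_\eps$ which satisfy (\ref{hyp}) with the parameters $(\delta_i,L_i,N_i)$. Write $L_i=\delta_i^{-\gamma_i}$. Then $\gamma_{i+1}=\max(\gamma_i/2,1/N_{i+1})$, so $\gamma_i\to0$. For fixed $j$ and all large $i$, (\ref{out2}) gives
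\[
\|g_{i+1}-g_i\|_{C^j}\leq\delta_i^{1/3-25j\gamma_i}\leq\delta_i^{1/4}.
\]
Hence the $g_i$ converge in $C^\infty$ to a metric $g\in\cU_\eps$, and $\cR(g)$ is a section of $\K$. \qed

\section{Proofs of Theorems \ref{const} and \ref{sigma}}\label{appl}
We need a background metric with bounds that do not depend on $M$.

\begin{lemma}\label{back}
Every closed $n$-manifold has a metric $g_0$ with $R_{g_0}=-1$ and $|Ric_{g_0}|\leq C(n)$.
\end{lemma}
\begin{proof}
By \cite{Aubin}, $S^n$ has a metric of negative scalar curvature. Points have zero capacity, so its conformal Laplacian has a negative Dirichlet eigenvalue on the complement of a small ball. Thus there is a metric $\gamma$ on $\mathbf R^n$ whose conformal Laplacian has first Dirichlet eigenvalue $-\beta<0$ on the unit ball. Let $\psi$ be the positive eigenfunction.

Scale a metric on $M$ until it is $C^4$-close to Euclidean in normal coordinates on every ball of radius $30$. Choose a maximal $10$-separated set. About each of its points replace the metric by $\gamma$ on the ball of radius $2$, using a fixed cutoff supported in the ball of radius $3$. The conformal Laplacian $\mathcal L$ of the resulting metric $g$ has a negative eigenvalue. By the negative case of the Yamabe problem, there is $u>0$ with $\mathcal Lu=-u^{(n+2)/(n-2)}$.

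The maximum principle gives $u\leq C(n)$. On each of the unit balls, Green's formula gives $\int\psi\,\mathcal Lu\leq-\beta\int\psi u$, so $\sup u^{4/(n-2)}\geq\beta$ there. Harnack's inequality now gives $u\geq1/C(n)$ on $M$, and the Schauder estimates bound $u$ in $C^2$. Take $g_0=u^{4/(n-2)}g$.
\end{proof}

Let $s_l$ be the sum of the $l$ smallest eigenvalues of $\mathring Z$. It is convex in $l$, vanishes for $l=0$ and $l=n$, and has minimum at most $-|\mathring Z|/2$. So $s_l\leq-|\mathring Z|/(2n)$ for $0<l<n$. Consequently
\begin{align}\label{crit}
\tr Z=\tr Y,\quad|\mathring Z|>2n^{3/2}|\mathring Y|\quad\Longrightarrow\quad Z\mbox{ strictly majorizes }Y .
\end{align}

\begin{proof}[Proof of Theorem \ref{const}]
If the metric exists, its Ricci eigenspaces split $TM$. Conversely, take $g_0$ from Lemma \ref{back}. We may assume that the given splitting is $g_0$-orthogonal. It then defines a section of the separated constraint given by the $\lambda_i$ and $m_i$. On this constraint $|\mathring Z|\geq(\lambda_r-\lambda_1)/\sqrt2$. By (\ref{crit}), Theorem \ref{main} applies when $C_n$ is large.
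\end{proof}

\begin{proof}[Proof of Theorem \ref{sigma}]
(i) Take $g_0$ from Lemma \ref{back}. For $k=2$ use a spherical constraint with $c$ large. It has a section, because the trace-free part of $\cS$ has rank greater than $n$.

Let $k\geq3$. The symmetric matrices having an eigenvalue of multiplicity $m$ form a set of codimension $m(m+1)/2-1$. So a generic section $X$ of $\cS$ has all multiplicities at most $\sqrt{2n+2}$. By compactness there is $\eps>0$ such that no interval of length $2\eps$ contains more than $\sqrt{2n+2}$ eigenvalues of any $X(x)$. Choose an odd continuous function $\zeta$ with $|\zeta|\leq1$ and $\zeta=1$ on $[\eps,\infty)$, and put
\[
\psi_x(s)=\tfrac1n\tr\zeta(sI-X(x)),\qquad Y(x)=\psi_x(X(x)).
\]
The eigenvalues of $Y(x)$ are within $2\sqrt{2n+2}/n$ of the numbers $(2i-n-1)/n$, $1\leq i\leq n$. Consider the map
\[
\Phi_x(p)=\Big(\tfrac1n\tr\,(Y+p(Y))^l\Big)_{l=1}^k
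\]
on the space of polynomials $p$ of degree less than $k$. As $n\to\infty$ it converges in $C^2_{loc}$, uniformly in $M$ and $x$, to the map $p\mapsto\big(\frac12\int_{-1}^1(s+p(s))^lds\big)_l$. The derivative of the limit at $0$ is invertible. Hence for $n\geq n_k$ there is a nonempty open set of $c\in\mathbf R^k$ for which $\Phi_x(p_x)=c$ has a solution $p_x$ continuous in $x$.

Choose such a $c$ outside the null set of values of $(\frac1n\tr Z^l)_{l\leq k}$ on matrices with fewer than $k$ distinct eigenvalues. On the corresponding level set $I,Z,\dots,Z^{k-1}$ are independent. The level set is therefore a compact manifold. It defines a separated constraint $\K'$, with the section $Y+p_x(Y)$. By (\ref{crit}), Theorem \ref{main} applies to $\{s\mathring Z-\frac1nI:Z\in\K'\}$ for large $s$. On this constraint the first $k$ power sums are constant, and hence so are $\sigma_1,\dots,\sigma_k$.

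(ii) By \cite{Lohkamp}, $M$ has a metric $g_0$ with $Ric_{g_0}<0$. Put $a_1=-\rho(x)$ and $a_j=1$ for $j\neq1$, and consider the polynomial
\[
\sum_{j=0}^na_j\,\eps^{j(j-1)/2}\,z^{n-j}.
\]
After the substitution $z=\eps^{j-1}y$, the terms with indices $j-1$ and $j$ dominate as $\eps\to0$. So for small $\eps>0$ the roots are simple, negative and smooth in $x$, and
\[
\lambda_j(x)=-\eps^{j-1}\big(a_j/a_{j-1}+o(1)\big).
\]
Their sum is $\rho$, and their other elementary symmetric functions are constant. For $1\leq l<n$, the sum $\lambda_1+\dots+\lambda_l$ tends to $\rho$, while the corresponding sum for $Ric_{g_0}$ exceeds $\rho$. An orthonormal frame gives a section of the constraint defined by the $\lambda_j$, so Theorem \ref{main} applies.
\end{proof}

\section{Remarks on the hypotheses and on positive curvature}\label{remarks}
Suppose that $\K$ prescribes all the eigenvalues, and that metrics $g_i$ satisfying $\K$ converge to a smooth metric $g_0$ in $C^1$. By (\ref{quasi}), $\cR(g_i)\to\cR(g_0)$ as distributions. The set of tensors majorized by a given one is closed and convex, so the elements of $\K_x$ majorize $Ric_{g_0}(x)$. Thus the majorization hypothesis in Theorem \ref{main} is necessary in this case, apart from its strictness.

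The invertibility hypothesis cannot simply be omitted. A flat torus satisfies the other hypotheses for any simple spectrum of trace zero, but every scalar-flat metric on a torus is flat \cite{GL}.

By (\ref{crit}), the majorization hypothesis is easiest to meet near an Einstein metric. This gives examples of positive curvature.

\begin{corollary}
Any seven real numbers with positive sum, at least three of which are distinct, are the Ricci eigenvalues at every point of a smooth metric on $S^7$.
\end{corollary}
\begin{proof}
Scale the lengths of the Hopf circles of the unit sphere by $\tau\neq1$ close to $1$. The resulting metric has $R/6=8-\tau^2$, and its first nonzero Laplace eigenvalue is $6+\tau^{-2}>8-\tau^2$ (see \cite{Tanno}). So $6\Delta+R$ is invertible. Rescale the metric so that $R$ is the given sum. Its trace-free Ricci tensor tends to zero as $\tau\to1$, and $S^7$ is parallelizable, so Theorem \ref{main} applies.
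\end{proof}

In dimension three the Ricci tensor determines the curvature tensor. Theorem \ref{main}(ii) and Lemma \ref{back} therefore show that all closed orientable three-manifolds carry curvature homogeneous $C^2$ metrics, modelled on one and the same curvature tensor. We do not know whether these can be taken smooth. When three distinct eigenvalues are prescribed in dimension three, $V(Z,\xi)=0$ for every noncharacteristic $\xi$. When only two distinct eigenvalues are prescribed, in any dimension, every $\xi=\xi_1+\xi_2$ is characteristic, as one sees by taking $y=\xi_1-\xi_2$. In both cases Proposition \ref{span} fails, and a different method would be needed.

\end{document}
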